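\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\Tt}{{\mathbb T}}
\newcommand{\Ee}{{\mathbb E}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\Bd}{{\mathcal B}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\pa}{\partial}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\title[Anomalous dissipation in forced gas dynamics]{Anomalous dissipation of energy in randomly forced one dimensional compressible Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{Introduction}
The zeroth law of turbulence makes two claims about the permanent regime of a fluid stirred by a fixed large scale force \cite{Frisch}. As the viscosity $\nu$ tends to zero, the mean energy remains bounded, and the mean dissipation rate
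\[
\epsilon=\nu\langle|\nabla u|^2\rangle
\]
remains bounded away from zero. When the force is white in time, It\^o's formula gives the rate at which energy enters, and the difficulty lies in the first claim. The Poincar\'e inequality yields a bound of order $\nu^{-1}$, which is the correct order for the heat equation. Any improvement must show that the nonlinearity carries energy to small scales, whatever the state of the fluid.

For the three dimensional incompressible equations, even an energy bound $o(\nu^{-1})$ is a hypothesis, from which the $4/5$ law was derived in \cite{BCPW}. The known deterministic bounds on $\epsilon$ are upper bounds in terms of the energy \cite{DF}. Anomalous dissipation on finite time intervals has been constructed with forces that depend on the viscosity \cite{BD,CP26}. The full law is a theorem for the Burgers equation \cite{EKMS,BK}, and stationary regimes exist for a class of inviscid scalar conservation laws \cite{DV}. Those proofs use one-sided bounds, $L^1$ contraction or the linear structure of the scalar kinetic equation.

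A compressible gas has none of these properties in general. Stationary solutions of the stochastic compressible Navier-Stokes equations were obtained at fixed viscosity in \cite{BFHM}, and invariant measures in one dimension, for a linear pressure law, in \cite{CGT}. Berthelin and Vovelle \cite{BV} constructed solutions of the stochastic isentropic Euler equations and raised the question of a permanent regime, in which shocks alone must balance the input. Stationary solutions were found in \cite{KTT} after adding a linear damping, which removes energy directly. Without forcing, bounded periodic entropy solutions decay \cite{CF}, but that theorem is not uniform in the size of the data. We know of no earlier bound on the mean energy of the forced, undamped gas that is independent of the viscosity.

In this paper we prove such a bound, and with it the zeroth law, for
\[
\pa_t\rho+\pa_x(\rho u)=0,\qquad
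\pa_t(\rho u)+\pa_x(\rho u^2+p(\rho))-\nu\pa_x^2u=\rho\,\pa_tW
\]
on the circle. Here $p$ is proportional to $\rho^\gamma$ with $1<\gamma\le3$, and $W$ is a fixed Brownian motion, smooth in $x$ and of any amplitude. If $\En$ is the energy in the frame of the center of mass, we show that
\[
\langle\En\rangle\le C,\qquad 0<C^{-1}\le\nu\langle|\pa_xu|^2\rangle\le C,
\]
with $C$ independent of $\nu\in(0,1]$ and of the initial data. A single forced mode, such as $\sin2\pi x$, is enough.

The plan comes from the proofs of \emph{absence} of anomalous dissipation by Constantin and Ramos \cite{CR} and by Constantin, Tarfulea and Vicol \cite{CTV}; see also \cite{FS}. One denies the desired statement, takes long time averages, and passes to a stationary statistical object at zero viscosity. The balance laws of the inviscid equation then show that this object cannot exist. We apply this plan to the opposite conclusion. Suppose that states of very large energy dissipate a negligible fraction of it. In units adapted to their speed, they live for a very long time at vanishing viscosity, and their averages define a stationary distribution of velocities. The limit inherits an exact balance for every pair of entropies, and these balances turn out to be incompatible.

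The main obstacle is that large energy means large Mach number. The pressure then disappears from the limit, except in rare and very dense collisions, so the known reductions of Young measures \cite{DiP,CPe} do not apply. We first show that the limiting distribution has compact support and no atoms. This forces collisions at intermediate densities to be rare. A covering argument then shows that dense collisions cannot occur without intermediate ones.

Several tools are borrowed. The entropies are those of Lions, Perthame and Tadmor \cite{LPT}. Their production by physical viscosity is controlled as in Chen and Perepelitsa \cite{CPe}, through the functional of Kanel' \cite{Kanel} and of Bresch and Desjardins \cite{BrD}. The pair balance is a form of Tartar's commutation relation \cite{Tartar}, proved with an interaction functional as in \cite{Bony,GP,GJO}. The covering argument is of the kind used by Gehring \cite{Gehring} and, for positive Jacobians, by M\"uller \cite{Muller}.

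Section 2 presents the equations and their balance laws. In section 3 we state a deterministic inequality between energy and dissipation, and we construct the stationary limit of a sequence that violates it. In section 4 we prove the pair balance, and in section 5 we use it to exclude the limit. Section 6 contains the main theorem and some remarks.

\section{Forced, Viscous Isentropic Gas}
We work on $\Tt=\Rr/{\mathbb Z}$ with total mass $\int\rho\,dx=1$. We fix $1<\gamma\le3$ and set
\[
\theta=\frac{\gamma-1}2,\qquad \alpha=\frac{\gamma-1}{2\gamma},\qquad c=\rho^\theta,\qquad p=\frac{\theta^2}{\gamma}\rho c^2 .
\]
The constant in the pressure is a choice of units. The equations are
\begin{equation}\label{ns}
\rho_t+(\rho u)_x=0,\qquad du+\Big(uu_x+\frac{p_x-\nu u_{xx}}\rho\Big)dt=dW .
\end{equation}
Here $W=\sum_{i=1}^M\sigma_i(x)\beta_i(t)$, the $\beta_i$ are independent standard Brownian motions, and $\sigma=(\sigma_1,\dots,\sigma_M)$ is smooth. The function $v=u-W$ solves
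\begin{equation}\label{path}
\rho_t+(\rho u)_x=0,\qquad \rho(v_t+uv_x)+p_x=\nu u_{xx}-\rho uW_x,\qquad u=v+W .
\end{equation}
This system makes sense for any $W$ that is continuous in time with values in $C^\infty(\Tt)$. By a solution we mean that $\rho>0$ and that $\rho$ and $v$ are $C^1$ in time with values in $C^\infty(\Tt)$.

Let $\bar u=\int\rho u\,dx$ and $b=\nu\rho_x/\rho^2$. We define
\[
\En=\int\Big(\frac\rho2(u-\bar u)^2+\frac p{\gamma-1}\Big)dx,\qquad
\Bd=\int\Big(\frac\rho2(u-\bar u+b)^2+\frac p{\gamma-1}\Big)dx .
\]
The mean velocity is subtracted because it is a martingale on which no friction acts. The rate of energy input is
\[
I(\rho)=\frac14\iint|\sigma(x)-\sigma(y)|^2\rho(x)\rho(y)\,dx\,dy\le I_0:=\|\sigma\|_{L^\infty}^2 .
\]

\begin{prop}\label{exist}
Let $\nu>0$. Let $\rho_0>0$ and $u_0$ be smooth and independent of the $\beta_i$, with $\int\rho_0\,dx=1$ and $\Ee(\En(0)+\Bd(0))<\infty$. Then \eqref{ns} has a unique global adapted solution, and for $s\le t$
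\begin{align}
\Ee\En(t)+\nu\,\Ee\int_s^t\|u_x\|_{L^2}^2&=\Ee\En(s)+\Ee\int_s^tI(\rho),\label{bal1}\\
\Ee\Bd(t)+\nu\,\Ee\int_s^t\|c_x\|_{L^2}^2&=\Ee\Bd(s)+\Ee\int_s^tI(\rho).\label{bal2}
\end{align}
\end{prop}

Local existence and uniqueness for \eqref{path} hold path by path, by the usual iteration between a transport equation and a parabolic equation \cite{AKM}. No time derivative of $W$ is involved. Let $D_t=\pa_t+u\pa_x$. The continuity equation gives $D_tb=-\nu u_{xx}/\rho$, so $u+b$ obeys the second equation of \eqref{ns} without the viscous term. Also $\int\rho b\,dx=0$ and $\int bp_x\,dx=\nu\|c_x\|_{L^2}^2$. It\^o's formula now gives
\[
d\En=\big(I(\rho)-\nu\|u_x\|_{L^2}^2\big)dt+dM_1,\qquad
d\Bd=\big(I(\rho)-\nu\|c_x\|_{L^2}^2\big)dt+dM_2,
\]
where the $M_i$ are local martingales whose quadratic variations grow at rates at most $CI_0\En$ and $CI_0\Bd$.

It follows that $\En$, $\Bd$, $\bar u$ and $\int\|u_x\|_{L^2}^2dt$ are almost surely bounded on bounded intervals of existence. Since $\rho=1$ at some point,
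\[
\|\log\rho\|_{L^\infty}\le\nu^{-1}\int\rho|b|\,dx\le2\nu^{-1}(\En+\Bd)^{1/2}.
\]
Thus $\rho$ is bounded above, below and in $H^1$. Multiplying the equation for $v$ by $-v_{xx}/\rho$ and using $\|u\|_{L^\infty}\in L^2_t$, we bound $v$ in $L^\infty_tH^1\cap L^2_tH^2$. Higher derivatives then obey linear Gronwall inequalities, and the solution is global. By Fatou's lemma $\Ee\En$ and $\Ee\Bd$ grow at most linearly, so the $M_i$ are martingales. This proves \eqref{bal1} and \eqref{bal2}.

We turn to the entropies. Let $w$ be the probability measure on $[-1,1]$ with density proportional to $(1-s^2)^\lambda$, where
\[
\lambda=\frac{3-\gamma}{2(\gamma-1)}\ge0 .
\]
We think of a state $(\rho,v)$ as a cloud of velocities $\xi=v+cs$, with $s$ distributed according to $w$. We write
\[
[\psi]=\int\psi(v+cs)\,dw(s),\qquad[s\psi]=\int s\,\psi(v+cs)\,dw(s),\qquad\eta_\psi=\rho[\psi].
\]
Because $\int s^2dw=\alpha$, the choice $\psi=\xi^2/2$ gives $\eta_\psi=\frac12\rho v^2+\frac p{\gamma-1}$. Because $w$ has a bounded density, for each $R>0$
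\begin{equation}\label{wide}
(|v|+c)\,w\{s:|v+cs|\le R\}\le CR .
\end{equation}
Indeed, the set is empty unless $|v|\le R+c$, and its measure is at most $\min(1,CR/c)$.

\begin{lemma}\label{ent}
Let $\rho,v$ solve \eqref{path} with $p=\theta^2\rho c^2/\gamma$, where $c$ is any positive constant multiple of $\rho^\theta$. For smooth $\psi$ we have $\pa_t\eta_\psi+\pa_xQ_\psi=S_\psi$, where
\begin{align*}
Q_\psi&=u\eta_\psi+\theta\rho c[s\psi]-\nu u_x[\psi'],\\
S_\psi&=-\nu u_x\pa_x[\psi']-\rho W_x\big(u[\psi']+\theta c[s\psi']\big).
\end{align*}
In particular $|S_\psi|\le C\|\psi\|_*h$, where $\|\psi\|_*=\|\psi'\|_{L^\infty}+\|\psi''\|_{L^\infty}$ and
\[
h=\nu(u_x^2+c_x^2+W_x^2)+\rho|W_x|(|u|+c).
\]
\end{lemma}

We have $D_tc=-\theta c(v_x+W_x)$, and therefore
\[
\pa_t\eta_\psi+\pa_x(u\eta_\psi)=[\psi'](-p_x+\nu u_{xx}-\rho uW_x)-\theta\rho c[s\psi'](v_x+W_x).
\]
It remains to check that $[\psi']p_x+\theta\rho c[s\psi']v_x=\pa_x(\theta\rho c[s\psi])$. This follows from $p_x=\theta\rho cc_x$, from $(\rho c)_x=(1+\theta^{-1})\rho c_x$, and from
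\[
c\,[(1-s^2)\psi']=2(\lambda+1)[s\psi]=(1+\theta^{-1})[s\psi],
\]
which is an integration by parts in $s$.

We will also need a bound on the maximum of the density. For $c=\rho^\theta$ we have $\pa_x\rho^{\gamma/2}=\frac\gamma{\gamma-1}\rho^{1/2}c_x$, so $\|\rho\|_{L^\infty}^\gamma\le C(1+\|c_x\|_{L^2}^2)$. Since $2\alpha=1-1/\gamma$, for $\nu\le1$ we obtain
\begin{equation}\label{rhomax}
\nu\|\rho\|_{L^\infty}\le C\nu^{2\alpha}\big(1+\nu\|c_x\|_{L^2}^2\big).
\end{equation}

\section{Long Time Averages at High Energy}
The following deterministic statement says that a large energy cannot be held without being dissipated.

\begin{thm}\label{det}
There exists $C_0=C_0(\gamma)$ with the following property. Let $0<\nu\le1$ and $0<T\le1$. Let $\rho,v$ solve \eqref{path} on $[0,T]$, with $\int\rho\,dx=1$, $\bar u(0)=0$, $W(\cdot,0)=0$ and
\[
T\sup_{0\le t\le T}\|W(\cdot,t)\|_{C^1}\le C_0^{-1}.
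\]
Then
\[
\En(0)\le C_0\Big(\frac1{T^2}+K+\frac{\nu^\alpha K}T\Big),\qquad
K=\nu\int_0^T\!\!\int(u_x^2+c_x^2)\,dx\,dt .
\]
\end{thm}

The proof, by contradiction, ends in section 5. If the theorem fails, there is a sequence of solutions, indexed by $n$, along which $U=\En(0)^{1/2}$ satisfies
\begin{equation}\label{seq}
UT\to\infty,\qquad\frac K{U^2}\to0,\qquad\frac{\nu^\alpha K}{TU^2}\to0,\qquad T\sup_t\|W\|_{C^1}\to0 .
\end{equation}
All of these quantities depend on $n$, and $U\to\infty$. We multiply time by $U$, and we divide $u$, $v$, $W$, $c$ and $\nu$ by $U$. Until the end of section 5 these five letters denote the rescaled quantities, and $\nu_0$ denotes the original viscosity. Then \eqref{path} and Lemma \ref{ent} hold with
\[
c=\rho^\theta/U,\qquad\nu=\nu_0/U,\qquad0\le t\le\tau:=UT .
\]
We have $\tau\to\infty$, $\tau\le U$ and $\tau\sup_t\|W\|_{C^1}\to0$. In this part of the paper we use the long time average
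\[
\langle g\rangle=\frac1\tau\int_0^\tau\!\!\int g\,dx\,dt .
\]
The distribution of velocities at time $t$ is the probability measure $F_n(t)$ on $\Rr$ defined by
\[
\int\psi\,dF_n(t)=\int\eta_\psi(x,t)\,dx .
\]
We collect all the error terms in the nonnegative function
\[
e=h+\nu|u_x|(1+\rho).
\]

\begin{lemma}\label{limit}
As $n\to\infty$,
\[
\sup_t\Big|\int\xi^2dF_n(t)-2\Big|\to0,\qquad\int_0^\tau\!\!\int h\,dx\,dt\to0,\qquad\langle e\rangle\to0 .
\]
After passing to a subsequence, there is a probability measure $F$ with mean zero such that $F_n(t_n)\to F$ weakly for every choice of $t_n\in[0,\tau]$.
\end{lemma}

Let $E(t)=\frac12\int\xi^2dF_n(t)$, so that $E(0)=1$. Lemma \ref{ent} with $\psi=\xi^2/2$ gives
\[
|E'|\le C\int\nu(u_x^2+W_x^2)\,dx+C\|W\|_{C^1}(1+E).
\]
In the new variables $\iint\nu(u_x^2+c_x^2)=K/U^2\to0$. The first two claims now follow from Gronwall's inequality and $\tau\sup_t\|W\|_{C^1}\to0$. Next, $\langle\nu|u_x|\rangle^2\le\langle h\rangle\to0$. Using $\int\rho^2dx\le\|\rho\|_{L^\infty}$, and \eqref{rhomax} in the original variables, we get
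\[
\langle\nu|u_x|\rho\rangle^2\le\langle\nu u_x^2\rangle\langle\nu\rho^2\rangle
\le\frac K{TU^3}\cdot\frac{C\nu_0^{2\alpha}}U\Big(1+\frac KT\Big).
\]
This tends to zero by \eqref{seq}, and so $\langle e\rangle\to0$.

The measures $F_n(0)$ have mean zero and second moment $2$. A subsequence therefore converges to a probability measure $F$ of mean zero. For $\psi\in C_0^\infty(\Rr)$, Lemma \ref{ent} gives
\[
\Big|\int\psi\,dF_n(t)-\int\psi\,dF_n(0)\Big|\le C\|\psi\|_*\iint h\to0,
\]
and the lemma is proved.

\section{Inviscid Limit and Pair Balance}
The next lemma compares pairs of velocities taken at the same point with pairs taken at independent points.

\begin{defi}
A finite or countable family $(\psi_j,k_j)$ of pairs of smooth functions is admissible, with constant $A$, if
\[
\|\psi_j\|_*+\|k_j\|_*\le A,\qquad\sum_j\big(|\psi_j(\xi)|+|k_j(\xi)|\big)\le A(1+|\xi|),
\]
and if in every state
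\[
\sum_j\big|[\psi_j']\eta_{k_j}-[k_j']\eta_{\psi_j}\big|\le A\rho .
\]
For such a family we put $H(\xi,\xi')=(\xi-\xi')\sum_j\psi_j(\xi)k_j(\xi')$ and
\[
D=\theta\rho^2\iint H(v+cs,v+cs')\,dw(s)\,dw(s'),\qquad
G(t)=\iint H\,dF_n(t)\,dF_n(t).
\]
\end{defi}

We will use three kinds of admissible families:
\begin{itemize}
\item the single pair $\psi=\xi$, $k=1$;
\item a single pair with $\|\psi\|_*<\infty$ and $k\in C_0^\infty$, for which the last condition follows from \eqref{wide};
\item families with uniformly bounded $\|\cdot\|_*$ norms for which the sum $\sum_j(|\psi_j|+|k_j|)$ is bounded.
\end{itemize}

\begin{lemma}\label{pair}
We have $\langle\rho c^2\rangle\to0$. For each admissible family,
\begin{equation}\label{pb}
\sup_{0\le t_1\le t_2\le\tau}\frac1\tau\Big|\int_{t_1}^{t_2}\Big(\int D\,dx-G(t)\Big)dt\Big|\to0 .
\end{equation}
\end{lemma}

Consider first one pair $(\psi,k)$, with its own $D$ and $G$. A bar over $\eta$, $Q$ or $S$ denotes the spatial mean, and $N_\psi=\int|\psi|\,dF_n(t)$. Let $\Psi$ and $Z$ be the primitives in $x$, with mean zero, of $\eta_\psi-\bar\eta_\psi$ and $S_\psi-\bar S_\psi$. Then
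\[
|\Psi|\le2N_\psi,\qquad|Z|\le C\|\psi\|_*\int h\,dx,\qquad\Psi_t=-(Q_\psi-\bar Q_\psi)+Z .
\]
It follows that
\begin{equation}\label{inter}
\begin{split}
\frac d{dt}\int\eta_k\Psi\,dx={}&-\int(Q_\psi\eta_k-Q_k\eta_\psi)\,dx+(\bar Q_\psi\bar\eta_k-\bar Q_k\bar\eta_\psi)\\
&+\int(S_k\Psi+\eta_kZ)\,dx .
\end{split}
\end{equation}
In the first integrand the terms containing $u\eta_\psi\eta_k$ cancel, and
\begin{equation}\label{local}
Q_\psi\eta_k-Q_k\eta_\psi=D-\nu u_x\big([\psi']\eta_k-[k']\eta_\psi\big).
\end{equation}
For the second term we write $\bar Q_\psi=\int\xi\psi\,dF_n+r_\psi$, with
\[
r_\psi=\int\big(W\eta_\psi-(1-\theta)\rho c[s\psi]-\nu u_x[\psi']\big)dx .
\]
Since $w$ is even, $|[s\psi]|\le c\|\psi'\|_{L^\infty}$. Hence
\[
|r_\psi|\le\|W\|_{L^\infty}N_\psi+\|\psi\|_*\int(\rho c^2+e)\,dx,
\]
and the second term of \eqref{inter} equals $G+r_\psi\bar\eta_k-r_k\bar\eta_\psi$.

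We integrate \eqref{inter} in time and sum over the family. The sum of the viscous terms in \eqref{local} is at most $Ae$. Every other error term contains a factor $N_{\psi_j}$ or $N_{k_j}$, and $\sum_j(N_{\psi_j}+N_{k_j})\le CA$ by Lemma \ref{limit}. Thus the left hand side of \eqref{pb} is at most
\begin{equation}\label{err}
C_A\big(\tau^{-1}+\|W\|_{L^\infty}+\langle e\rangle+\langle\rho c^2\rangle\big).
\end{equation}
This expression is bounded. For $\psi=\xi$ and $k=1$ we have $D=\theta\alpha\rho^2c^2$, and $G$ is the variance of $F_n(t)$. We deduce that $\langle\rho^2c^2\rangle\le C$. For any $L>0$ we separate $\rho\le L$ from $\rho>L$ and find
\[
\langle\rho c^2\rangle\le L^{2\theta}U^{-2}+C/L .
\]
Therefore $\langle\rho c^2\rangle\to0$. Then \eqref{err} tends to zero, and the lemma is proved.

\section{Exclusion of the Limit}
We show first that a group of particles with nearly equal velocities cannot coexist with much faster ones.

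\begin{lemma}\label{atoms}
The measure $F$ has compact support, has no atoms, and satisfies $\int\xi^2dF=2$.
\end{lemma}

Suppose that $m=F([\xi_0-\delta,\xi_0+\delta])>0$. Put
\[
N_0=48\,(3/2)^\lambda,\qquad R=4N_0\delta/m .
\]
We claim that
\begin{equation}\label{tail}
\frac1\tau\int_0^\tau\!\!\int_{|\xi-\xi_0|\ge3R}(\xi-\xi_0)^2\,dF_n(t)\,dt\to0 .
\end{equation}
To lighten the notation we measure velocities from $\xi_0$, which does not change the factor $\xi-\xi'$ in $H$. Let $\psi$ be smooth and odd, with $\xi\psi\ge0$, $\psi=0$ on $[-2R,2R]$, and $\psi=\xi$ for $|\xi|\ge3R$. Let $k_1$ and $k_2$ be smooth even cutoffs with values in $[0,1]$. We take $k_1$ equal to $1$ on $[-\delta,\delta]$ and supported in $[-2\delta,2\delta]$, and $k_2$ equal to $1$ on $[-R/2,R/2]$ and supported in $[-R,R]$. We use the pair $(\psi,k)$ with
\[
k=k_1-\frac{N_0\delta}Rk_2=k_1-\frac m4k_2 .
\]

For this pair $D\le0$ in every state. To see this, let $\chi$ be the probability density of $v+cs$. On its support it is proportional to $(c^2-(\xi-v)^2)^\lambda$, and
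\[
D=\theta\rho^2\int\psi(\xi)\chi(\xi)\Big(\int(\xi-\xi')k(\xi')\chi(\xi')\,d\xi'\Big)d\xi .
\]
By symmetry it suffices to show that the inner integral is nonpositive when $\xi\ge2R$ and $\chi(\xi)>0$. Let $\chi_0$ be the supremum of $\chi$ on $[-2\delta,2\delta]$. If $|\xi''|\le2\delta$ and $R/4\le\xi'\le R/2$, then $\xi'$ lies between $\xi''$ and $\xi$, and $\xi-\xi'\ge\frac23(\xi-\xi'')$. The function $c^2-(\cdot-v)^2$ is concave and is nonnegative at $\xi$. Hence $\chi\ge(2/3)^\lambda\chi_0$ on $[R/4,R/2]$. Consequently
\[
\int(\xi-\xi')k_1\chi\,d\xi'\le6\xi\delta\chi_0,\qquad
\int(\xi-\xi')k_2\chi\,d\xi'\ge\frac{\xi R}8\Big(\frac23\Big)^\lambda\chi_0,
\]
and the choice of $N_0$ gives the sign.

On the other hand, for large $n$ and all $t$,
\[
\int k\,dF_n(t)\ge\frac m2,\qquad\Big|\int\xi'k\,dF_n(t)\Big|\le(2+N_0)\delta\le\frac{mR}2 .
\]
Since $|\xi|\ge2R$ on the support of $\psi$, it follows that $G(t)\ge\frac m4\int\xi\psi\,dF_n(t)$. Now \eqref{pb} gives \eqref{tail}.

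By \eqref{tail} and Lemma \ref{limit}, $F$ is supported in $[\xi_0-3R,\xi_0+3R]$. No second moment escapes to infinity in the time average, so $\int\xi^2dF=2$. If $\xi_0$ were an atom, we could let $\delta\to0$ with $m$ bounded below, and conclude that $F$ is a point mass. This is impossible for a measure with mean $0$ and second moment $2$. The lemma is proved.

As a consequence,
\[
\omega(\delta):=(F\otimes F)\{|\xi-\xi'|\le6\delta\}\to0\quad\mbox{as }\delta\to0 .
\]
The pair balance turns this into a bound on the states in which $c$ is comparable to $\delta$.

\begin{lemma}\label{small}
There is $C=C(\gamma)$ such that for each $\delta>0$
\[
\limsup_{n\to\infty}\big\langle\rho^2\min(c^2,\delta^3/c)\big\rangle\le C\delta^2\omega(\delta).
\]
\end{lemma}

Let $0\le k_0\le1$ be smooth, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. For $j\in{\mathbb Z}$ put $k_j(\xi)=k_0(\xi/\delta-j)$ for $j\ne0$, with the same formula defining the member $j=0$ of the family, and put $\psi_j=(\xi-j\delta)k_j$. This family is admissible. Only the symmetric part of $H$ contributes to $D$ and $G$, and it is
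\[
H_{\rm sym}=\frac12(\xi-\xi')^2\sum_jk_0(\xi/\delta-j)\,k_0(\xi'/\delta-j).
\]
It satisfies
\[
\frac12(\xi-\xi')^2\one_{|\xi-\xi'|\le\delta}\le H_{\rm sym}\le C\delta^2\one_{|\xi-\xi'|\le6\delta}.
\]
The density of $w$ is bounded below on $[-\frac12,\frac12]$, so the lower bound gives
\[
D\ge C^{-1}\rho^2c^2\min(1,\delta/c)^3 .
\]
The upper bound and Lemma \ref{limit} give $\limsup_n\sup_tG(t)\le C\delta^2\omega(\delta)$. The result follows from \eqref{pb}.

From now on we fix $k\in C_0^\infty(\Rr)$ with $0\le k\le1$ and $k=1$ on the support of $F$, and we take $\psi=\xi k$. For this pair
\[
H_{\rm sym}=\tfrac12(\xi-\xi')^2k(\xi)k(\xi'),\qquad0\le D\le2\rho^2c^2 .
\]
By Lemmas \ref{limit} and \ref{atoms}, $G(t)$ converges uniformly to the variance of $F$, which is $2$. Hence, by \eqref{pb},
\begin{equation}\label{two}
\big\langle D\,\one_{1<t<\tau-1}\big\rangle\to2 .
\end{equation}
We will contradict \eqref{two}. The constants below may depend on $k$, but not on $n$ or $\delta$. We denote by $B_r$ an open square of half side $r$ in $\Tt\times(0,\tau)$, and by $B_{2r}$ the concentric square of twice the size.

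\begin{lemma}\label{rev}
For large $n$, if $r\le\frac18$ and $B_{2r}\subset\Tt\times(0,\tau)$, then
\[
\iint_{B_r}D\le C\Big(\frac1r\iint_{B_{2r}}\rho\Big)^2+C\iint_{B_{2r}}e .
\]
\end{lemma}

We regard $B_{2r}$ as a subset of the plane. Let $\zeta\in C_0^\infty(B_{2r})$ satisfy $0\le\zeta\le1$, $\zeta=1$ on $B_r$ and $|\nabla\zeta|\le C/r$. For $\phi=k$ and $\phi=\psi$ we put
\[
a_\phi=\zeta\eta_\phi,\qquad f_\phi=\pa_ta_\phi+\pa_x(\zeta Q_\phi)=\zeta S_\phi+\zeta_t\eta_\phi+\zeta_xQ_\phi .
\]
Since $\phi$ has compact support, \eqref{wide} gives $|\eta_\phi|+|Q_\phi|\le C(\rho+\nu|u_x|)$. Therefore
\[
\|f_\phi\|_{L^1(\Rr^2)}\le CY,\qquad Y=\frac1r\iint_{B_{2r}}(\rho+\nu|u_x|)+\iint_{B_{2r}}h .
\]
For large $n$ we have $\iint h\le1$ and $\nu\le1$. The Cauchy-Schwarz inequality then gives
\[
Y^2\le C\Big(\frac1r\iint_{B_{2r}}\rho\Big)^2+C\iint_{B_{2r}}h .
\]
Because $a_k\ge0$, we have $\|a_k(t)\|_{L^1(\Rr)}=\int a_k\,dx\le CY$ at each time. The same bound holds for $a_\psi$, since $|a_\psi|\le Ca_k$. Now
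\begin{align*}
\frac d{dt}\iint_{y<x}a_k(x)a_\psi(y)\,dx\,dy={}&-\int\zeta^2(Q_\psi\eta_k-Q_k\eta_\psi)\,dx\\
&+\iint_{y<x}\big(f_k(x)a_\psi(y)+a_k(x)f_\psi(y)\big)dx\,dy .
\end{align*}
We integrate over all times and use \eqref{local}. This gives $\iint\zeta^2D\le CY^2+C\iint_{B_{2r}}\nu|u_x|\rho$, and proves the lemma.

We can now finish the proof of Theorem \ref{det}. Fix $0<\delta<1$ and let
\[
\Lambda=(\delta U)^{1/\theta},\qquad g=\Lambda\rho+e .
\]
Thus $\rho>\Lambda$ exactly when $c>\delta$. Since $\theta\le1$, we have $\Lambda\ge\delta U$ for large $n$.

Consider a point with $\rho>\Lambda$ and $1<t<\tau-1$. The mean of $g$ over small squares centered at that point exceeds $\Lambda^2$. Over squares with $\frac1{40}\le r\le\frac14$, the mean is at most
\[
20\Lambda+400\,\tau\langle e\rangle\le20\Lambda+400\,U\langle e\rangle,
\]
which is less than $\Lambda^2$ for large $n$. Hence there is a largest $r\le\frac14$ for which the mean equals $\Lambda^2$, and this $r$ is less than $\frac1{40}$. By the Vitali covering lemma, we can select disjoint squares $B^i$ of this kind such that the dilates $5B^i$ cover all the points under consideration.

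By maximality, the mean of $\rho$ over $10B^i$ is at most $\Lambda$, and the mean of $e$ is at most $\Lambda^2$. Lemma \ref{rev} gives
\[
\iint_{5B^i}D\le C\Lambda^2|B^i| .
\]
On the other hand,
\[
\Lambda^2|B^i|=\iint_{B^i}g\le\frac12\Lambda^2|B^i|+\iint_{B^i}\big(\Lambda\rho\,\one_{\rho>\Lambda/2}+e\big).
\]
Summing over the disjoint squares, we obtain
\begin{equation}\label{cover}
\big\langle D\,\one_{\rho>\Lambda}\one_{1<t<\tau-1}\big\rangle\le C\big\langle\Lambda\rho\,\one_{\rho>\Lambda/2}\big\rangle+C\langle e\rangle .
\end{equation}
If $\rho\ge\Lambda$, then $\Lambda/\rho=(\delta/c)^{1/\theta}\le\delta/c$. If $\Lambda/2<\rho<\Lambda$, then $\delta/2<c<\delta$. In both cases
\[
\Lambda\rho\le8\delta^{-2}\rho^2\min(c^2,\delta^3/c).
\]
Finally, where $\rho\le\Lambda$ we have $D\le2\rho^2c^2=2\rho^2\min(c^2,\delta^3/c)$. Combining these facts with \eqref{two}, \eqref{cover} and Lemma \ref{small}, we find
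\[
2\le C\omega(\delta),
\]
with $C$ independent of $\delta$. This is false for small $\delta$, and Theorem \ref{det} is proved.

\section{Conclusion}
We return to the original variables. Let $\Sigma^2=\sum_i\|\sigma_i\|_{H^2}^2$, and assume $\Sigma>0$.

\begin{thm}\label{main}
Let $1<\gamma\le3$ and $0<\nu\le1$. Every solution given by Proposition \ref{exist} satisfies
\begin{equation}\label{energy}
\limsup_{t\to\infty}\frac1t\int_0^t\Ee\En(s)\,ds\le C\big(1+\Sigma^{4/3}+\nu^\alpha\Sigma^2\big),
\end{equation}
where $C$ depends only on $\gamma$. Suppose in addition that $\sigma(x)\ne\sigma(y)$ for almost every $(x,y)$. Then there is $\epsilon_0>0$, depending only on $\gamma$ and $\sigma$, such that
\begin{equation}\label{anom}
\epsilon_0\le\liminf_{t\to\infty}\frac\nu t\int_0^t\Ee\|u_x\|_{L^2}^2ds\le\limsup_{t\to\infty}\frac\nu t\int_0^t\Ee\|u_x\|_{L^2}^2ds\le I_0 .
\end{equation}
\end{thm}

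Let $T\in(0,1]$ be a time to be chosen, and let $t_j=jT$. On $[t_j,t_{j+1}]$ we use the frame that moves with the constant velocity $V=\bar u(t_j)$. This changes neither $\En$ nor the dissipation
\[
K_j=\nu\int_{t_j}^{t_{j+1}}\!\!\int(u_x^2+c_x^2)\,dx\,dt .
\]
In this frame the initial momentum is zero, and \eqref{path} holds with
\[
W_j(x,t)=\sum_i\int_0^t\sigma_i(x+Vs)\,d\beta_i(t_j+s).
\]
The velocity $V$ is measurable with respect to the past ${\mathcal F}_{t_j}$. Doob's inequality in $H^2\subset C^1$ therefore gives
\[
\Ee\Big(\sup_{t\le T}\|W_j\|_{C^1}^2\,\Big|\,{\mathcal F}_{t_j}\Big)\le C_1T\Sigma^2
\]
with an absolute constant $C_1$. We choose
\[
T=\min\big\{1,(2C_1C_0^2\Sigma^2)^{-1/3}\big\}.
\]
By Chebyshev's inequality, the hypothesis of Theorem \ref{det} on $W_j$ holds with conditional probability at least $\frac12$. Since $\En(t_j)$ is ${\mathcal F}_{t_j}$-measurable,
\[
\frac12\Ee\En(t_j)\le C_0\Big(\frac1{T^2}+\Big(1+\frac{\nu^\alpha}T\Big)\Ee K_j\Big).
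\]
The functionals $\En$ and $\Bd$ are nonnegative, so \eqref{bal1} and \eqref{bal2} give
\[
\sum_{j<N}\Ee K_j\le\Ee\big(\En(0)+\Bd(0)\big)+2I_0NT .
\]
Also $\Ee\En(t)\le\Ee\En(t_j)+I_0T$ on $[t_j,t_{j+1}]$. Hence the left hand side of \eqref{energy} is at most $C(T^{-2}+I_0T+\nu^\alpha I_0)$. Since $I_0\le C\Sigma^2$, this proves \eqref{energy}.

The upper bound in \eqref{anom} is immediate from \eqref{bal1}. For the lower bound, let $E_*$ be the right hand side of \eqref{energy} at $\nu=1$. For $0<a<1$, \eqref{bal1} gives
\[
at\big(\Ee\En(t)-I_0at\big)\le\int_0^t\Ee\En(s)\,ds .
\]
Thus $\limsup t^{-1}\Ee\En(t)\le aI_0$ for every such $a$, and so $t^{-1}\Ee\En(t)\to0$. By \eqref{bal1} again, it suffices to bound the time average of $\Ee I(\rho)$ from below.

The probability densities with $\int p\,dx\le2(\gamma-1)E_*$ form a weakly compact subset of $L^\gamma(\Tt)$. On this set $I$ is weakly continuous, because its kernel is continuous. It is strictly positive, because its kernel is positive almost everywhere. Its minimum, which we call $2\epsilon_0$, is therefore positive. By \eqref{energy} and Chebyshev's inequality,
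\[
\liminf_{t\to\infty}\frac1t\int_0^t{\mathbb P}\big(\En(s)\le2E_*\big)\,ds\ge\frac12 .
\]
This gives \eqref{anom} and completes the proof of the theorem.

In particular, \eqref{energy} and \eqref{anom} hold for every statistically stationary regime of $(\rho,u-\bar u)$ in the class of Proposition \ref{exist}. As $\nu\to0$, the bound on the energy for strong forcing is of order $\Sigma^{4/3}$, which is the dimensional prediction $U^3\sim\Sigma^2$. Solutions of \eqref{ns} are also planar solutions of the barotropic equations on $\Tt^2$ and $\Tt^3$, so the theorem provides flows with a dissipative anomaly in those dimensions, under a smooth force that does not depend on $\nu$. It says nothing about solutions that are not planar.

The restriction $\gamma\le3$ entered through $\lambda\ge0$ and $\theta\le1$. The randomness of the force was used only in \eqref{bal1}, \eqref{bal2} and in the present section. We have not constructed the limiting stationary solution of the Euler equations, and we have not studied uniqueness of the permanent regime. Theorem \ref{main} supplies the uniform energy bound that such a construction needs. The method requires a family of entropies rich enough to test any range of velocities, and two dissipative balances that together control their production. The first of these has no known substitute for incompressible flow in three dimensions.

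\end{document}
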